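\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,dsfont}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\1}{\mathds{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Lsc}[1]{L^{\rm sc}_{#1}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Berezin--Li--Yau with the second Weyl term]{The Berezin--Li--Yau inequality\\ with the second Weyl term}
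\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Riesz means of order $\geq1$ of the Dirichlet Laplacian on an arbitrary open set $\Omega\subset\R^d$ of finite measure. We prove that the second Weyl term of the ball of measure $|\Omega|$ can be subtracted from the Berezin--Li--Yau bound, up to a relative error that decays like a power of $\sqrt\Lambda|\Omega|^{1/d}$, where $\Lambda$ is the spectral parameter. Both the order and the constant of this correction are optimal. The perimeter of the ball can be replaced by a regularized perimeter of $\Omega$. The results extend to the planar Landau Hamiltonian when the field is small compared with $\Lambda$.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $d\geq2$, let $\Omega\subset\R^d$ be a nonempty open set of finite measure, and let $-\Delta_\Omega$ be the Dirichlet Laplacian in $L^2(\Omega)$. The inequality of Berezin \cite{Be} and of Li and Yau \cite{LY} says that, for $\gamma\geq1$ and $\Lambda>0$,
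\begin{equation}\label{eq:bly}
\Tr(-\Delta_\Omega-\Lambda)_-^\gamma\leq \Lsc{\gamma,d}\,|\Omega|\,\Lambda^{\gamma+\frac d2},
\qquad
\Lsc{\gamma,d}:=\frac{\Gamma(1+\gamma)}{(4\pi)^{d/2}\,\Gamma(1+\gamma+d/2)}\,,
\end{equation}
where $x_\pm=\max\{\pm x,0\}$. The right side is the first term in Weyl's law. For a fixed bounded Lipschitz set the second term is also known \cite{FL1,FL2}: as $\Lambda\to\infty$,
\begin{equation}\label{eq:weyl}
\Tr(-\Delta_\Omega-\Lambda)_-^\gamma= \Lsc{\gamma,d}|\Omega|\Lambda^{\gamma+\frac d2}-\frac14\Lsc{\gamma,d-1}\Per(\Omega)\Lambda^{\gamma+\frac{d-1}2}\,(1+o(1))\,.
\end{equation}
Here $\Per$ denotes the perimeter. If $\Omega$ is a ball, the term $o(1)$ is $O(\Lambda^{-1/22})$; see \cite[Theorem 1.2]{FL2}.

Many authors have tried to capture part of this second term in a uniform inequality. Melas \cite{Me} found a correction of relative order $\Lambda^{-1}$ involving the moment of inertia of $\Omega$; see \cite{GJL} for a recent refinement. For $\gamma\geq3/2$, corrections of the right order $\Lambda^{-1/2}$ are due to Weidl \cite{We} and to Geisinger, Laptev and Weidl \cite{GLW}, and the case $\gamma=1$ is posed as a problem in \cite{We}. For $\gamma=1$ there are results for planar sets with some boundary regularity \cite{KVW} and for convex sets \cite{FL1,FL3}.

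The work closest to ours is that of Frank, Larson and Pfeiffer \cite{FLP}, who assume only that $|\Omega|<\infty$. They show that the right side of \eqref{eq:bly} can be multiplied by
\begin{equation}\label{eq:flp}
1-c\,e^{-c'\sqrt\Lambda|\Omega|^{1/d}},
\end{equation}
and they prove analogues for Neumann conditions and for the Landau Hamiltonian. Another improvement depending only on the measure appears in \cite{WX}.

How large can a correction depending only on $|\Omega|$ be? Let $\Omega^*$ be the centered ball with $|\Omega^*|=|\Omega|$. By \eqref{eq:weyl}, one cannot hope to subtract asymptotically more than the second Weyl term of $\Omega^*$. We show that this much can be subtracted. We also obtain a gain in terms of the asymmetry
$$
\alpha(\Omega):=|\Omega|^{-1}\inf_{x\in\R^d}|\Omega\,\triangle\,(\Omega^*+x)|\,.
$$

\begin{theorem}\label{thm:laplace}
For $d\geq2$ and $\gamma\geq1$ there are constants $c,C>0$ such that, for every nonempty open set $\Omega\subset\R^d$ of finite measure and every $\Lambda>0$,
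\begin{multline*}
\Tr(-\Delta_\Omega-\Lambda)_-^\gamma\leq \Lsc{\gamma,d}|\Omega|\Lambda^{\gamma+\frac d2}\\
-\frac14\Lsc{\gamma,d-1}\Per(\Omega^*)\Lambda^{\gamma+\frac{d-1}2}\Bigl(1+c\,\alpha(\Omega)^2-C\bigl(\sqrt\Lambda|\Omega|^{\frac1d}\bigr)^{-\frac1{12}}\Bigr).
\end{multline*}
\end{theorem}

Thus the exponential in \eqref{eq:flp} is replaced by the optimal power $(\sqrt\Lambda|\Omega|^{1/d})^{-1}$ with the optimal constant. The theorem carries information when $\sqrt\Lambda|\Omega|^{1/d}$ is large. For the complementary range see Remark \ref{rem:small}.

Theorem \ref{thm:laplace} determines the first two terms in the corresponding shape optimization problem. Asymptotic optimality of the ball was proved among convex sets in \cite{La,FL1,FL3} and among disjoint unions of convex sets in \cite{FL4}. For general open sets the question is stated as open in \cite{FL2,FL4,Ba}.

\begin{corollary}\label{cor:shape}
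Let $d\geq2$ and $\gamma\geq1$.
\begin{enumerate}
\item[(a)] Let $\Lambda\geq1$ and let $\Omega\subset\R^d$ be open with $|\Omega|=1$. Then
$$
\Tr(-\Delta_\Omega-\Lambda)_-^\gamma\leq\Tr(-\Delta_{\Omega^*}-\Lambda)_-^\gamma+C\Lambda^{\gamma+\frac{d-1}2-\frac1{24}}.
$$
If $\Tr(-\Delta_\Omega-\Lambda)_-^\gamma\geq\Tr(-\Delta_{\Omega^*}-\Lambda)_-^\gamma$, then $\alpha(\Omega)\leq C\Lambda^{-1/48}$.
\item[(b)] Let $\Omega$ be as in Theorem \ref{thm:laplace}, let $k\geq1$ and put $\Lambda_k:=(k/(\Lsc{0,d}|\Omega|))^{2/d}$. Then the eigenvalues $\lambda_1\leq\lambda_2\leq\ldots$ of $-\Delta_\Omega$ satisfy
$$
\sum_{j=1}^k\lambda_j\geq\frac d{d+2}\,k\Lambda_k+\frac14\Lsc{1,d-1}\Per(\Omega^*)\Lambda_k^{\frac{d+1}2}\Bigl(1+c\,\alpha(\Omega)^2-Ck^{-\frac1{12d}}\Bigr).
$$
\end{enumerate}
The constants depend only on $d$ and $\gamma$.
\end{corollary}

In the plane, part (b) gives
$$
|\Omega|\sum_{j=1}^k\lambda_j\geq 2\pi k^2+\frac{8\pi}3\,k^{3/2}-Ck^{3/2-1/24},
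$$
and the constants $2\pi$ and $8\pi/3$ are both sharp. An exact comparison with the disk is false, since for infinitely many $k$ the disk is not even a local minimizer \cite{Ba}.

Next we add a constant magnetic field. Let $d=2$, $B>0$ and $A(x)=\frac B2(x_2,-x_1)$. We write $H=(-i\nabla+A)^2$ for the Landau Hamiltonian in $L^2(\R^2)$ and $H_\Omega$ for its Dirichlet realization in $L^2(\Omega)$. Erd\H os, Loss and Vougalter \cite{ELV} proved that, for $\gamma\geq1$,
\begin{equation}\label{eq:elv}
\Tr(H_\Omega-\Lambda)_-^\gamma\leq|\Omega|\,G^B_\gamma(\Lambda)\,,\qquad G^B_\gamma(\Lambda):=\frac B{2\pi}\sum_{k=1}^\infty\bigl(B(2k-1)-\Lambda\bigr)_-^\gamma\,.
\end{equation}

\begin{theorem}\label{thm:landau}
For $\gamma\geq1$ there are constants $c,C>0$ such that, for every nonempty open set $\Omega\subset\R^2$ of finite measure and all $B,\Lambda>0$,
\begin{multline*}
\Tr(H_\Omega-\Lambda)_-^\gamma\leq|\Omega|\,G^B_\gamma(\Lambda)\\
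-\frac14\Lsc{\gamma,1}\Per(\Omega^*)\Lambda^{\gamma+\frac12}\Bigl(1+c\,\alpha(\Omega)^2-C(\Lambda|\Omega|)^{-\frac1{24}}-C(B/\Lambda)^{\frac1{19}}\Bigr).
\end{multline*}
\end{theorem}

Both theorems follow from a bound that involves the geometry of $\Omega$ itself. For $\ell>0$ we define the \emph{perimeter at resolution $\ell$} by
$$
P_\ell(\Omega):=\sup\Bigl\{\int_\Omega\dv X\,dx:\ X\in C^1_c(\R^d;\R^d),\ |X|\leq1,\ \Lip X\leq\ell^{-1}\Bigr\}.
$$

\begin{remark}\label{rem:per}
We record three properties of this quantity.
\begin{enumerate}
\item[(a)] It is finite, since $P_\ell(\Omega)\leq d|\Omega|/\ell$. By De Giorgi's definition of the perimeter, it increases to $\Per(\Omega)\in[0,\infty]$ as $\ell\downarrow0$.
\item[(b)] If $\Omega$ is bounded and of class $C^2$, then $P_\ell(\Omega)=\Per(\Omega)$ for small $\ell$. To see this, take for $X$ an extension of the outer unit normal.
\item[(c)] Fix an even, nonnegative $\varphi\in C_c^\infty(\{|x|<1\})$ with integral one, and put $\varphi_r=r^{-d}\varphi(\cdot/r)$. If $r=\|\nabla\varphi\|_1\ell$, then $\|\nabla(\varphi_r*\1_\Omega)\|_1\leq P_\ell(\Omega)$. Indeed, $X=\varphi_r*Y$ is admissible for every $Y\in C_c^1$ with $|Y|\leq1$.
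\end{enumerate}
\end{remark}

To treat both operators at once, we allow $B=0$ in every dimension and then put $A=0$ and $G^0_\gamma(\Lambda)=\Lsc{\gamma,d}\Lambda^{\gamma+d/2}$. Whenever $B>0$, it is understood that $d=2$.

\begin{theorem}\label{thm:general}
For $d\geq2$ and $\gamma\geq1$ there is a constant $C$ such that, for every open set $\Omega\subset\R^d$ of finite measure, all $\Lambda,\ell>0$ and all $B\geq0$,
\begin{multline*}
\Tr(H_\Omega-\Lambda)_-^\gamma\leq|\Omega|\,G^B_\gamma(\Lambda)\\
-\frac14\Lsc{\gamma,d-1}P_\ell(\Omega)\Lambda^{\gamma+\frac{d-1}2}\Bigl(1-C(\sqrt\Lambda\,\ell)^{-\frac1{11}}-C(B/\Lambda)^{\frac1{19}}\Bigr).
\end{multline*}
\end{theorem}

By Remark \ref{rem:per}(b) and \eqref{eq:weyl}, for $B=0$ this bound is sharp to second order on every bounded smooth set.

Let us be clear about what is not proved here. We do not treat Neumann conditions or exponents $\gamma<1$. Our magnetic bounds improve on \cite{FLP} only when $B/\Lambda$ is small. We do not expect the exponents in the error terms to be optimal.

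The main difficulty is that the boundary of $\Omega$ may have structure on the scale $\Lambda^{-1/2}$, and one has to show that no such structure is better than a flat wall. We consider a set lying between two parallel half-spaces and remove its irregular part by sliding a filled half-space across it. The Riesz mean then changes at a rate given by the mass that a certain spectral measure has below $\Lambda$. We first relax the problem so that all transverse modes propagate at energies above $\Lambda$. At these energies the measure is then dominated by that of a flat wall. The difference of the two measures has total mass zero, so below $\Lambda$ the comparison is reversed, and this is the inequality we need.

Viewing the Laplacian as a one-dimensional operator with operator-valued coefficients is an idea of Laptev and Weidl \cite{LW}. Trading negative against positive spectrum by means of a high-energy expansion is the mechanism behind the trace formulas of Zakharov and Faddeev \cite{ZF}. To pass to general sets we use the standard IMS localization formula and the remainder identity that underlies \cite{FLP}.

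Section \ref{sec:wall} contains the comparison with a flat wall. In Section \ref{sec:proof} we prove the three theorems for $\gamma=1$. Section \ref{sec:higher} deals with $\gamma>1$ and with Corollary \ref{cor:shape}.

\section{Optimality of the flat wall}\label{sec:wall}

\subsection{The key bound}

Let $\cG$ be a finite-dimensional complex Hilbert space and $T\geq0$ an operator on $\cG$. Let $s_1<s_2$, and let $(V_t)_{t\in\R}$ be a piecewise constant family of subspaces of $\cG$ with finitely many jumps, such that
$$
V_t=\{0\}\ \text{ for }t<s_1\,,\qquad V_t=\cG\ \text{ for }t>s_2\,.
$$
We denote by $Q_t$ the orthogonal projection onto $V_t$ and put $Q_t^\perp=1-Q_t$. Let $\beta:\R\to[0,1]$ be a Lipschitz function that vanishes on $(-\infty,s_2]$ and equals $1$ near $+\infty$. Traces of differential operators against finite rank operators are understood in the sense of quadratic forms.

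\begin{theorem}\label{thm:wall}
Let $\Gamma$ be a finite rank operator in $L^2(\R;\cG)$ with $0\leq\Gamma\leq1-\beta^2$. Assume that every $u\in\ran\Gamma$ belongs to $H^1$ and satisfies $u(t)\in V_t$ almost everywhere. Then
$$
\Tr\bigl((-\partial_t^2-T)\Gamma\bigr)+\frac2{3\pi}\int_\R\Tr\bigl((Q_t-\beta^2)T^{\frac32}\bigr)\,dt+\frac1\pi\Tr T^{\frac12}\int_\R|\beta'|^2\,dt\geq\frac14\Tr T\,.
$$
\end{theorem}

The right side is the boundary energy of a single Dirichlet endpoint. Both sides are continuous in $T$, so in the proof we may and do assume that $T$ is positive definite.

\subsection{The pressure on the wall}

For $s_1\leq s\leq s_2<L$ let $S_{s,L}$ be the selfadjoint operator in
$$
\bigl\{u\in L^2((s_1,L);\cG):\ u(t)\in V_t\text{ for a.e. }t<s\bigr\}
$$
generated by the form $\int(|u'|^2-\langle u,Tu\rangle)\,dt$, defined on the elements of this space that belong to $H^1_0$. It has an orthonormal basis of eigenfunctions $u_j$, with eigenvalues $E_j\geq-\|T\|$.

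Suppose that $s\in(s_1,s_2)$ is not a jump point. Then $u_j$ is smooth on either side of $s$, and $u_j'(s-)=Q_su_j'(s+)$. We define the measure
$$
\nu_{s,L}:=\sum_j|Q_s^\perp u_j'(s+)|^2\,\delta_{E_j}\,.
$$

\begin{lemma}\label{lem:pressure}
If $s\in(s_1,s_2)$ is not a jump point, then
$$
\liminf_{L\to\infty}\nu_{s,L}((-\infty,0))\geq\frac2{3\pi}\Tr\bigl(Q_s^\perp T^{\frac32}\bigr)\,.
$$
\end{lemma}

We use the following standard facts; see, for instance, \cite[Section 3.4]{Te}. An analytic function $f$ on the upper half-plane with $\im f\geq0$ satisfies
$$
\im f(z)=b\im z+\int_\R\frac{\im z}{|E-z|^2}\,d\nu(E)\,,\qquad b=\lim_{\eta\to\infty}\eta^{-1}\im f(i\eta)\,,
$$
with a unique measure $\nu$. This measure is the vague limit of $\pi^{-1}\im f(E+i\eta)\,dE$ as $\eta\downarrow0$. Pointwise convergence of such functions implies vague convergence of their measures.

\begin{proof}
We abbreviate $V=V_s$ and $Q=Q_s$. For $\im z>0$ let $K=K(z)=(T+z)^{1/2}$, with the principal branch. Its real and imaginary parts are positive definite.

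\medskip
\emph{Step 1.} We represent $\nu_{s,L}$ by an analytic function. Since $z$ is not real, for each $g\in V$ there is a unique $v\in H^1((s_1,s);\cG)$ with $v(t)\in V_t$, $v(s_1)=0$ and $v(s)=g$ that solves $-v''-Tv=zv$ weakly, the test functions being those in $H_0^1$ with values in $V_t$. Define $m(z)g:=v'(s-)$. Then $m(z)$ is an operator on $V$, analytic in $z$ and independent of $L$. By Green's formula,
$$
\im\langle g,m(z)g\rangle=-\im z\,\|v\|^2\leq0\,.
$$
On $(s,L)$, the solutions vanishing at $L$ satisfy $v'(s+)=-K_Lv(s+)$, where $K_L:=K\cot((L-s)K)$. Green's formula shows that $\im K_L<0$. In particular, $m+QK_LQ$ is invertible on $V$.

Given $f\in V^\perp$, put $g=-(m+QK_LQ)^{-1}QK_Lf$. Let $v$ consist of the left solution with $v(s-)=g$ and the right solution with $v(s+)=g+f$. By the choice of $g$ we have $v'(s-)=Qv'(s+)$. Moreover, $Q^\perp v'(s+)=M_L(z)f$ with
$$
M_L(z):=-Q^\perp K_LQ^\perp+Q^\perp K_LQ\,(m+QK_LQ)^{-1}QK_LQ^\perp\,.
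$$
Green's formula on the two intervals gives
$$
\im\langle f,M_L(z)f\rangle=\im z\,\|v\|^2\,,\qquad (E_j-z)\langle u_j,v\rangle=\langle u_j'(s+),f\rangle\,.
$$
We apply Parseval's identity to $v$ and sum over an orthonormal basis of $V^\perp$ to obtain
$$
\im\Tr M_L(z)=\int_\R\frac{\im z}{|E-z|^2}\,d\nu_{s,L}(E)\,.
$$

\medskip
\emph{Step 2.} As $L\to\infty$ we have $K_L\to-iK$. Hence $\Tr M_L(z)$ converges to $i\Tr(Q^\perp K)-F(z)$, where
$$
F(z):=\Tr\bigl(Q^\perp KQ\,R\,QKQ^\perp\bigr)\,,\qquad R:=(m-iQKQ)^{-1}.
$$
Let $\nu$ be the measure of the limit function. It is supported in $[-\|T\|,\infty)$, and by vague convergence
$$
\liminf_{L\to\infty}\nu_{s,L}((-\infty,0))\geq\nu((-\infty,0))\,.
$$
The function $i\Tr(Q^\perp K)$ has the measure $d\nu^0=\pi^{-1}\Tr\bigl(Q^\perp(T+E)_+^{1/2}\bigr)\,dE$, and
$$
\nu^0((-\infty,0))=\frac2{3\pi}\Tr\bigl(Q^\perp T^{\frac32}\bigr)\,.
$$
It therefore remains to show that $\nu((-\infty,0))\geq\nu^0((-\infty,0))$.

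\medskip
\emph{Step 3.} From $\im(m-iQKQ)\leq-Q(\re K)Q$ we infer that
\begin{equation}\label{eq:R}
\im R\geq0\qquad\text{and}\qquad\|R\|\leq\|(\re K)^{-1}\|\,.
\end{equation}
Let $\tau>0$ be the smallest eigenvalue of $T$, and let $E$ range over a compact subset of $(-\tau,\infty)$. Then $K(E+i\eta)=(T+E)^{1/2}+O(\eta)$ as $\eta\downarrow0$, and $(T+E)^{1/2}$ is selfadjoint and positive definite. By \eqref{eq:R}, $\im F(E+i\eta)\geq-C\eta$ uniformly in such $E$. Consequently,
\begin{equation}\label{eq:dom}
\nu\leq\nu^0\qquad\text{on }(-\tau,\infty)\supset[0,\infty)\,.
\end{equation}

Now let $z=i\eta$ with $\eta\to\infty$. Then $K=\sqrt z+O(\eta^{-1/2})$, so $Q^\perp KQ$ and $QKQ^\perp$ are $O(\eta^{-1/2})$. By \eqref{eq:R}, so is $R$. Thus $F(i\eta)=O(\eta^{-3/2})$. In particular, the coefficient $b$ vanishes for both analytic functions from Step 2, and
$$
\int_\R\frac{\eta^2}{E^2+\eta^2}\,d(\nu-\nu^0)(E)=-\eta\im F(i\eta)\longrightarrow0\,.
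$$
By \eqref{eq:dom}, the contribution of $[0,\infty)$ to the integral is nonpositive. The contribution of $(-\infty,0)$ converges to $(\nu-\nu^0)((-\infty,0))$. This number is therefore nonnegative, as claimed.
\end{proof}

\subsection{Proof of Theorem \ref{thm:wall}}

Put $\Phi_L(s):=\Tr(S_{s,L})_-$. This function is nonincreasing in $s$, because the form domain shrinks as $s$ grows.

\medskip
\emph{Step 1.} We claim that if $s$ is not a jump point and $\Phi_L$ is differentiable at $s$, then
\begin{equation}\label{eq:hadamard}
-\Phi_L'(s)\geq\nu_{s,L}((-\infty,0))\,.
\end{equation}
Choose a real $\zeta\in C_c^\infty(s_1,s_2)$ that equals $1$ near $s$ and is supported in an open interval on which $V_t$ is constant. For small $\epsilon>0$ put $\phi(t)=t+\epsilon\zeta(t)$. The map $u\mapsto\sqrt{\phi'}\,u\circ\phi$ preserves scalar products and $\int\langle u,Tu\rangle\,dt$. It takes the form domain of $S_{s,L}$ into that of $S_{s-\epsilon,L}$. The kinetic energy of $u_j$ changes by
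$$
\epsilon\int\bigl(2\zeta'|u_j'|^2+\zeta''\re\langle u_j,u_j'\rangle\bigr)\,dt+O(\epsilon^2)=\epsilon\int\zeta'e_j\,dt+O(\epsilon^2)\,,
$$
where $e_j:=|u_j'|^2+\langle u_j,(T+E_j)u_j\rangle$. Here we integrated by parts and used the eigenvalue equation. On the support of $\zeta$, the function $e_j$ is constant on either side of $s$. Hence
$$
\int\zeta'e_j\,dt=e_j(s-)-e_j(s+)=-|Q_s^\perp u_j'(s+)|^2.
$$
Using the images of the $u_j$ with $E_j<0$ as trial functions for $\Phi_L(s-\epsilon)$, we obtain \eqref{eq:hadamard}.

\medskip
\emph{Step 2.} By monotonicity, \eqref{eq:hadamard}, Fatou's lemma and Lemma \ref{lem:pressure},
$$
\liminf_{L\to\infty}\bigl(\Phi_L(s_1)-\Phi_L(s_2)\bigr)\geq\frac2{3\pi}\int_{s_1}^{s_2}\Tr\bigl(Q_s^\perp T^{\frac32}\bigr)\,ds\,.
$$
The operator $S_{s_1,L}$ is $-\partial_t^2-T$ on $(s_1,L)$ with Dirichlet conditions. For $\mu>0$, the trapezoidal rule gives
\begin{equation}\label{eq:interval}
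\sum_{j\geq1}\Bigl(\mu-\frac{\pi^2j^2}{l^2}\Bigr)_+=\frac2{3\pi}\,l\mu^{\frac32}-\frac\mu2+o(1)\qquad\text{as }l\to\infty\,.
\end{equation}
Applying this to the eigenvalues of $T$, we conclude that
\begin{equation}\label{eq:upper}
\Phi_L(s_2)\leq\frac2{3\pi}\int_{-\infty}^L\Tr\bigl(Q_tT^{\frac32}\bigr)\,dt-\frac12\Tr T+o(1)\,.
\end{equation}

\medskip
\emph{Step 3.} Let $\Pi_L$ be the negative spectral projection of $-\partial_t^2-T$ on $(-L,L)$ with Dirichlet conditions. Let $\phi_j$ and $\mu_j$ be the corresponding normalized eigenfunctions and eigenvalues. Put $n_L=\sum_j|\phi_j|^2$ and $e_L=\sum_j\mu_j|\phi_j|^2$. An integration by parts gives
$$
\Tr\bigl((-\partial_t^2-T)\beta\Pi_L\beta\bigr)=\int\beta^2e_L\,dt+\int|\beta'|^2n_L\,dt\,.
$$
The $\phi_j$ can be chosen as eigenvectors of $T$ times $L^{-1/2}\cos(\pi kt/2L)$ with $k$ odd, or times $L^{-1/2}\sin(\pi kt/2L)$ with $k$ even. So $n_L$ and $e_L$ are even functions. Being Riemann sums, they converge locally uniformly to $\frac1\pi\Tr T^{1/2}$ and $-\frac2{3\pi}\Tr T^{3/2}$, respectively. By evenness and \eqref{eq:interval},
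$$
\int_0^Le_L\,dt=-\frac2{3\pi}L\Tr T^{\frac32}+\frac14\Tr T+o(1)\,.
$$
Since $\beta^2-\1_{(0,\infty)}$ has compact support, it follows that
\begin{multline}\label{eq:sea}
\Tr\bigl((-\partial_t^2-T)\beta\Pi_L\beta\bigr)=-\frac2{3\pi}\Tr T^{\frac32}\int_{-\infty}^L\beta^2\,dt+\frac14\Tr T\\
+\frac1\pi\Tr T^{\frac12}\int_\R|\beta'|^2\,dt+o(1)\,.
\end{multline}
We have $0\leq\Gamma+\beta\Pi_L\beta\leq1$. For large $L$ the range of this operator lies in the form domain of $S_{s_2,L}$. By the variational principle,
$$
\Tr\bigl((-\partial_t^2-T)(\Gamma+\beta\Pi_L\beta)\bigr)\geq-\Phi_L(s_2)\,.
$$
We insert \eqref{eq:upper} and \eqref{eq:sea} and let $L\to\infty$. This proves the theorem.\qed

\subsection{Periodic boundary layers}

We apply Theorem \ref{thm:wall} on a cylinder $\T\times\R$, where $\T$ is a flat torus of dimension $d-1$. Let $T:=(1+\Delta_\T)_+$, which is an operator of finite rank. Let $U\subset\T\times(s_1,\infty)$ be a measurable set whose slices $U_t\subset\T$ are piecewise constant in $t$, with finitely many jumps, and equal to $\T$ for $t>s_2$.

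\begin{corollary}\label{cor:wall}
Let $\Gamma$ be a finite rank operator in $L^2(\T\times\R)$ with $0\leq\Gamma\leq1-\beta(t)^2$, whose range consists of $H^1$ functions vanishing outside $U$. Then
$$
\Tr\bigl((-\Delta-1)\Gamma\bigr)+\frac2{3\pi}\frac{\Tr T^{\frac32}}{|\T|}\int_{\T\times\R}(\1_U-\beta^2)+\frac1\pi\Tr T^{\frac12}\int_\R|\beta'|^2\geq\frac14\Tr T\,.
$$
\end{corollary}

\begin{proof}
The slices generate a finite partition $\{Y_i\}$ of $\T$. The space $\cG:=\sum_i\1_{Y_i}\ran T$ is finite-dimensional, contains $\ran T$, and is invariant under all $\1_{U_t}$. Let $\Pi$ be the projection onto $\cG$. Since $-\Delta_\T-1\geq-T$, and since $\Pi$ commutes with $\partial_t$ and $T=\Pi T\Pi$,
$$
\Tr\bigl((-\Delta-1)\Gamma\bigr)\geq\Tr\bigl((-\partial_t^2-T)\Pi\Gamma\Pi\bigr)\,.
$$
We apply Theorem \ref{thm:wall} to $\Pi\Gamma\Pi$ with $V_t=\1_{U_t}\cG$. The kernel of $T^{3/2}$ is constant on the diagonal, so $\Tr(Q_tT^{3/2})=|U_t|\Tr T^{3/2}/|\T|$.
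\end{proof}

\section{Proof of the bounds with a boundary term}\label{sec:proof}

In this section $\gamma=1$, and by scaling we may take $\Lambda=1$. Constants $c,C$ depend only on $d$. We write
$$
G:=G_1^B(1)\,,\qquad\sigma:=\tfrac14\Lsc{1,d-1}\,,\qquad\cD:=G|\Omega|-\Tr(H_\Omega-1)_-\,.
$$
By \eqref{eq:bly} and \eqref{eq:elv}, $\cD\geq0$. The theorems are therefore trivial for $B>1/2$ if their constant $C$ is large, and we assume $B\leq1/2$ from now on.

\subsection{Localization}

Let $\psi_j$ be orthonormal eigenfunctions for the eigenvalues $\lambda_j<1$ of $H_\Omega$, extended by zero. Put $\nabla_A=\nabla+iA$ and $\varrho=\sum_j|\psi_j|^2$. By the diamagnetic inequality and domain monotonicity of the heat kernel, $\varrho\leq e(4\pi)^{-d/2}$.

For a Lipschitz function $\chi:\R^d\to[0,1]$ we define
$$
\cD[\chi]:=G\int_\Omega\chi^2\,dx+\sum_j\bigl(\|\nabla_A(\chi\psi_j)\|^2-\|\chi\psi_j\|^2\bigr)\,.
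$$
The kernel of $(H-1)_-$ equals $G$ on the diagonal. Hence the sum is at least $-\Tr(\1_\Omega\chi(H-1)_-\chi\1_\Omega)=-G\int_\Omega\chi^2$, and so $\cD[\chi]\geq0$. The eigenvalue equation gives
\begin{equation}\label{eq:ims0}
\|\nabla_A(\chi\psi_j)\|^2=\lambda_j\|\chi\psi_j\|^2+\|\psi_j\nabla\chi\|^2.
\end{equation}
Thus every finite Lipschitz partition of unity $\sum_k\chi_k^2=1$ satisfies
\begin{equation}\label{eq:ims}
\cD=\sum_k\cD[\chi_k]-\int\varrho\sum_k|\nabla\chi_k|^2\,dx\,.
\end{equation}

\subsection{A rough bound}

The errors made in localizing will be absorbed by means of the next lemma. Its proof uses the two remainder terms from \cite[Section 3.1]{FLP} to control an off-diagonal block of $\1_\Omega$, in the spirit of \cite{FLLS}.

\begin{lemma}\label{lem:rough}
For all $v\in\R^d$,
$$
\int_{\R^d}|\1_\Omega(x+v)-\1_\Omega(x)|\,dx\leq C(1+|v|)\,\cD\,.
$$
\end{lemma}

\begin{proof}
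\emph{Step 1.} Let $P$ be the projection onto the span of the $\psi_j$, and let $\|\cdot\|_{\rm HS}$ be the Hilbert--Schmidt norm. Writing $H-1=(H-1)_+-(H-1)_-$, we find
$$
\cD=\|(H-1)_+^{1/2}P\|_{\rm HS}^2+\|(\1_\Omega-P)(H-1)_-^{1/2}\|_{\rm HS}^2\,.
$$
Put $\Pi_1=\1(H\leq1/2)$ and $\Pi_2=\1(H\leq2)$. Then
\begin{equation}\label{eq:off}
\|\Pi_2^\perp\1_\Omega\Pi_1\|_{\rm HS}\leq\|\Pi_2^\perp P\|_{\rm HS}+\|(\1_\Omega-P)\Pi_1\|_{\rm HS}\leq3\sqrt{\cD}\,.
\end{equation}
Let $f_i=\Pi_i(\cdot,0)$ and $n_i=\Pi_i(0,0)=\|f_i\|^2$. Since $B\leq1/2$, we have $c\leq n_i\leq C$. Also $\|\nabla_Af_i\|^2\leq2n_i$. By invariance under (magnetic) translations, $\Pi_1(x,y)\Pi_2(y,x)=k(x-y)$ with $k=f_1\overline{f_2}$. Hence, for every $\phi\in L^2\cap L^\infty$,
$$
\|\Pi_2^\perp\phi\,\Pi_1\|_{\rm HS}^2=\int\bigl(n_1-\tilde k(\xi)\bigr)|\widehat\phi(\xi)|^2\,d\xi\,,\qquad\tilde k(\xi):=\int k(x)e^{-i\xi\cdot x}\,dx\,,
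$$
where $\widehat\phi$ is the unitary Fourier transform. In particular, $n_1-\tilde k\geq0$. From $\nabla k=(\nabla_Af_1)\overline{f_2}+f_1\overline{\nabla_Af_2}$ we get $|\tilde k(\xi)|\leq C/|\xi|$. So \eqref{eq:off} implies that, for some $R_0$ depending only on $d$,
$$
\int_{|\xi|>R_0}|\widehat{\1_\Omega}(\xi)|^2\,d\xi\leq C\cD\,.
$$

\medskip
\emph{Step 2.} Let $u$ be obtained from $\1_\Omega$ by a fixed smooth, even, compactly supported Fourier multiplier with values in $[0,1]$ that equals $1$ for $|\xi|\leq R_0$. Then $\|u-\1_\Omega\|^2\leq C\cD$ and $\|\nabla u\|_\infty\leq C_0$.

Suppose that $|v|\leq1/(2C_0)$ and $\1_\Omega(x+v)\neq\1_\Omega(x)$. Then $|u-\1_\Omega|\geq1/4$ at $x$ or at $x+v$. By Chebyshev's inequality, the set of such $x$ has measure at most $C\cD$. For general $v$ we use the triangle inequality.
\end{proof}

We record the consequences that we need. For $r\geq1$, and with $\varphi_r$ as in Remark \ref{rem:per}(c),
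\begin{equation}\label{eq:moll}
\|\varphi_r*\1_\Omega-\1_\Omega\|_1\leq Cr\cD\,,\qquad\|\nabla(\varphi_r*\1_\Omega)\|_1\leq C\cD\,.
\end{equation}
For the second bound we used $\int\nabla\varphi_r=0$. The function
$$
\omega_r(x):=\frac1{|\{|v|<r\}|}\int_{|v|<2r}|\1_\Omega(x+v)-\1_\Omega(x)|\,dv
$$
satisfies
\begin{equation}\label{eq:omega}
\int\omega_r\,dx\leq Cr\cD\,,\qquad|\1_\Omega(x)-\1_\Omega(x')|\leq\omega_r(x)+\omega_r(x')\quad\text{if }|x-x'|\leq r\,.
\end{equation}
The last inequality follows by averaging the triangle inequality over a third point in the ball of radius $r$ around $x$.

\begin{remark}\label{rem:small}
Suppose that $\Omega$ occupies at most a fraction $\theta<1$ of every ball of radius $\rho$. Averaging Lemma \ref{lem:rough} over $|v|<\rho$ gives $\cD\geq c(1-\theta)|\Omega|/(1+\rho)$. One can always take $\theta=1/2$ and $\rho=C|\Omega|^{1/d}$. Together with \eqref{eq:al} below, this shows that the factor \eqref{eq:flp} can be replaced by $1-c/(1+\sqrt\Lambda|\Omega|^{1/d})$ for all $\Lambda>0$.
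\end{remark}

\subsection{A single column}

Let $N\geq N_0$, where $N_0$ is large and depends only on $d$. We put
$$
a=N^3,\qquad w=N^7,\qquad h=N^9,\qquad r_1=2\sqrt d\,a\,,\qquad r_2=\sqrt d\,w\,.
$$
Fix a unit vector $e$ and an orthonormal basis of $e^\perp$. Given a point $x$, we use coordinates $(y,t)\in\R^{d-1}\times\R$ with origin $x$ and with $t$ in the direction of $e$. The \emph{column} at $x$ is the box
$$
Z=Z(x):=\{|y_i|<w/2+a\text{ for all }i\,,\ -N<t<h+N\}\,.
$$
Its caps and its lateral layer are
$$
Z^-=Z\cap\{t<0\}\,,\qquad Z^+=Z\cap\{t>h\}\,,\qquad Z^{\rm lat}=Z\cap\{\max_i|y_i|>w/2-a\}\,.
$$

Let $\theta_0$ equal $0$ on $[0,h]$ and $\pi/2$ outside $(-N,h+N)$. Let $\theta_1(s)$ equal $0$ for $|s|\leq w/2-a$ and $\pi/2$ for $|s|\geq w/2+a$. Both functions are interpolated linearly in between. We define
$$
\chi_\perp(y)=\prod_{i=1}^{d-1}\cos\theta_1(y_i)\,,\qquad\chi=\chi_\perp(y)\cos\theta_0(t)\,,\qquad\beta(t)=\1_{t>h}\sin\theta_0(t)\,.
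$$
Then $Z=\{\chi>0\}$ and $\sum_{n\in\Z^{d-1}}\chi_\perp(y-wn)^2=1$. The squared sine of each of the angles is at most $1-\chi^2$. Therefore
\begin{equation}\label{eq:grad}
\begin{aligned}
\int\Bigl(|\nabla\chi|^2+\bigl|\nabla\sqrt{1-\chi^2}\bigr|^2\Bigr)&\leq\int_Z\Bigl(\theta_0'(t)^2+\sum_i\theta_1'(y_i)^2\Bigr)\\
&\leq C\Bigl(\frac{w^{d-1}}N+\frac{hw^{d-2}}a\Bigr)\leq\frac CN\,w^{d-1}.
\end{aligned}
\end{equation}
Finally, we introduce the error term
$$
\mathcal E(x):=\int_{Z^{\rm lat}}\omega_{r_1}+\int_{Z^-\cup Z^+}\omega_{r_2}+|Z^-|\bigl(\omega_{r_2}(x)+\omega_{r_2}(x+he)\bigr)\,.
$$

\begin{lemma}\label{lem:column}
Assume that $B\leq N^{-19}$, $x\notin\Omega$ and $x+he\in\Omega$. Then
$$
\cD[\chi]\geq(\sigma-C/N)\,w^{d-1}-C\mathcal E(x)\,.
$$
\end{lemma}

\begin{proof}
\emph{Step 1.} We build a periodic boundary layer out of reflected copies of the column. Let $\mathcal W$ be the group generated by the reflections in the hyperplanes $y_i=w/2+nw$ with $1\leq i\leq d-1$ and $n\in\Z$. Put
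$$
U:=\{t>h\}\cup\bigcup_{g\in\mathcal W}g(\Omega\cap Z)\,.
$$
We claim that every finite orthonormal system $\{u_j\}\subset C_c^\infty(\Omega)$ satisfies
\begin{multline}\label{eq:col1}
\sum_j\bigl(\|\nabla(\chi u_j)\|^2-\|\chi u_j\|^2\bigr)+\Lsc{1,d}\int_{\R^d}\chi_\perp^2(\1_U-\beta^2)\\
+\Lsc{0,d}\,w^{d-1}\int_\R|\beta'|^2\geq\sigma w^{d-1}.
\end{multline}
To prove this we may replace $\Omega$ by a finite union of open coordinate boxes that is contained in $\Omega$ and contains the supports of the $u_j$. Indeed, this only makes $U$ smaller. The slices of $U$ are then piecewise constant.

Let $\T=\R^{d-1}/(2nw\Z)^{d-1}$. The group $\mathcal W$ induces a group of $(2n)^{d-1}$ isometries of $\T\times\R$. Let $\Gamma$ be the sum of the images of $\Gamma_0=\sum_j|\chi u_j\rangle\langle\chi u_j|$ under these isometries. Since $\Gamma_0\leq\chi^2$ and the images of $\chi_\perp^2$ add up to one, we have $0\leq\Gamma\leq\cos^2\theta_0\leq1-\beta^2$. So Corollary \ref{cor:wall} applies with $s_1=-N$ and $s_2=h$. The invariance of $U$ gives
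$$
\int_{\T\times\R}(\1_U-\beta^2)=(2n)^{d-1}\int_{\R^d}\chi_\perp^2(\1_U-\beta^2)\,.
$$
We divide the resulting inequality by $(2n)^{d-1}=|\T|/w^{d-1}$ and let $n\to\infty$. Then $\Tr T^p/|\T|\to\Lsc{p,d-1}$ for $p>0$. Since $\frac2{3\pi}\Lsc{3/2,d-1}=\Lsc{1,d}$ and $\frac1\pi\Lsc{1/2,d-1}=\Lsc{0,d}$, we arrive at \eqref{eq:col1}.

\medskip
\emph{Step 2.} We show that
\begin{equation}\label{eq:col2}
\int_{\R^d}\chi_\perp^2(\1_U-\beta^2)\leq\int_\Omega\chi^2+C\mathcal E(x)\,.
\end{equation}
Considering separately the ranges $t<0$, $0<t<h$ and $t>h$, we see that the left side exceeds $\int_\Omega\chi^2$ by at most
$$
|Z^-\cap\Omega|+|Z^+\setminus\Omega|+|(Z\cap U\cap\{t<h\})\setminus\Omega|\,.
$$
If $p\in Z^-\cap\Omega$, then $1\leq\omega_{r_2}(p)+\omega_{r_2}(x)$, by \eqref{eq:omega} and because $x\notin\Omega$. Likewise, $1\leq\omega_{r_2}(p)+\omega_{r_2}(x+he)$ for $p\in Z^+\setminus\Omega$. So the first two measures together are at most $\mathcal E(x)$.

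If $p$ belongs to the third set, then $p=gp'$ with $p'\in\Omega\cap Z$ and $g\neq{\rm id}$. There are fewer than $3^{d-1}$ elements $g\neq{\rm id}$ for which $gZ$ meets $Z$. Each of them is a product of reflections in hyperplanes $y_i=\pm w/2$, with at most one reflection for each $i$. It follows that $p,p'\in Z^{\rm lat}$ and $|p-p'|\leq r_1$, so that $1\leq\omega_{r_1}(p)+\omega_{r_1}(p')$. The third measure is thus at most $2\cdot3^{d-1}\int_{Z^{\rm lat}}\omega_{r_1}$. This proves \eqref{eq:col2}.

\medskip
\emph{Step 3.} By density and Gram--Schmidt orthonormalization, \eqref{eq:col1} extends to the functions $u_j(p)=e^{iA(x)\cdot p}\psi_j(p)$. In this gauge the vector potential is $A-A(x)$, which is bounded by $CBh$ on $Z$. Hence
$$
\|\nabla(\chi u_j)\|^2\leq(1+Bh)\|\nabla_A(\chi\psi_j)\|^2+CBh\,\|\chi\psi_j\|^2.
$$
By \eqref{eq:ims0} and the bound on $\varrho$, both $\sum_j\|\nabla_A(\chi\psi_j)\|^2$ and $\sum_j\|\chi\psi_j\|^2$ are at most $C|Z|$. Moreover, $|G-\Lsc{1,d}|\leq CB$, since for $B>0$ the number $G$ is a Riemann sum for $\Lsc{1,2}$. The magnetic field therefore contributes an error of at most
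$$
CBh|Z|\leq CBh^2w^{d-1}\leq Cw^{d-1}/N\,.
$$
Since $\int|\beta'|^2\leq C/N$, the lemma follows from \eqref{eq:col1} and \eqref{eq:col2}.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:general} for $\gamma=1$]
Put $N:=\min\{\ell^{1/11},B^{-1/19}\}$. If $N<N_0$, the claim follows from $\cD\geq0$. So let $N\geq N_0$, and let $X$ be admissible in the definition of $P_\ell(\Omega)$. We have to show that
\begin{equation}\label{eq:goal}
\sigma\int_\Omega\dv X\,dx\leq(1+C/N)\,\cD\,.
\end{equation}

\medskip
\emph{Step 1.} We bound the left side by the measure of the set of base points to which Lemma \ref{lem:column} applies. Let $f=\varphi_h*\1_\Omega$. By \eqref{eq:moll} and $|\dv X|\leq d/\ell$,
$$
\int_\Omega\dv X\,dx\leq-\int X\cdot\nabla f\,dx+\frac CN\,\cD\,.
$$
Tile $\R^d$ by a grid of cubes $\cC$ of side length $N^{10}=Nh$. Let $\cC_r$ be the set of points of $\cC$ at distance more than $r$ from $\partial\cC$. By averaging over translations of the grid and using \eqref{eq:moll}, we can choose the grid so that
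$$
\sum_\cC\int_{\cC\setminus\cC_{5h}}|\nabla f|\,dx\leq\frac CN\,\cD\,.
$$
From now on we keep only the finitely many cubes that meet the support of $X$. The oscillation of $X$ on a cube is at most $C/N$. Hence
$$
-\int X\cdot\nabla f\,dx\leq\sum_\cC\Bigl|\int_\cC\nabla f\,dx\Bigr|+\frac CN\,\cD\,.
$$
For each cube choose a unit vector $e=e_\cC$ with $|\int_\cC\nabla f|=\int_\cC\partial_ef$, and put
$$
\Sigma_\cC:=\{x\in\cC_{3h}:\ x\notin\Omega\,,\ x+he\in\Omega\}\,.
$$
For $0\leq s\leq h$ we have $\cC_{5h}\subset\cC_{4h}+se\subset\cC$. Averaging over $s$ gives
$$
\int_\cC\partial_ef\,dx\leq\frac1h\int_{\cC_{4h}}\bigl(f(x+he)-f(x)\bigr)\,dx+\int_{\cC\setminus\cC_{5h}}|\nabla f|\,dx\,.
$$
The first term on the right is at most $|\Sigma_\cC|/h$, because $0\leq\varphi_h*\1_{\cC_{4h}}\leq\1_{\cC_{3h}}$. Altogether,
\begin{equation}\label{eq:geom}
\int_\Omega\dv X\,dx\leq\frac1h\sum_\cC|\Sigma_\cC|+\frac CN\,\cD\,.
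\end{equation}

\medskip
\emph{Step 2.} For each cube take a lattice $\mathcal L_\cC$ whose fundamental cell is a column in the direction $e_\cC$, and translate it uniformly at random. The columns $Z(x)$ with $x\in\mathcal L_\cC\cap\cC_{3h}$ are disjoint and contained in $\cC$.

Consider the cut-off functions of all columns with $x\in\mathcal L_\cC\cap\Sigma_\cC$, for all our cubes. We complete them to a partition of unity by one further function $\chi_0$. By \eqref{eq:ims}, $\cD[\chi_0]\geq0$, \eqref{eq:grad} and Lemma \ref{lem:column},
$$
\cD\geq\sum_\cC\sum_{x\in\mathcal L_\cC\cap\Sigma_\cC}\Bigl((\sigma-C/N)\,w^{d-1}-C\mathcal E(x)\Bigr).
$$
We take expectations. This replaces the inner sum by $|Z|^{-1}\int_{\Sigma_\cC}dx$. Note that
$$
|Z|\leq(1+C/N)\,w^{d-1}h\,,\qquad|Z^{\rm lat}|\leq C\frac aw\,|Z|\,,\qquad|Z^\pm|\leq\frac Nh\,|Z|\,.
$$
By Fubini's theorem and \eqref{eq:omega},
$$
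\frac1{|Z|}\sum_\cC\int_{\cC_{3h}}\mathcal E(x)\,dx\leq C\frac aw\int\omega_{r_1}+C\frac Nh\int\omega_{r_2}\leq C\Bigl(\frac{a^2}w+\frac{Nw}h\Bigr)\cD\leq\frac CN\,\cD\,.
$$
Consequently,
$$
(1+C/N)\,\cD\geq(\sigma-C/N)\,\frac1h\sum_\cC|\Sigma_\cC|\,.
$$
Together with \eqref{eq:geom} this proves \eqref{eq:goal}. We take the supremum over $X$ and note that $N^{-1}\leq\ell^{-1/11}+B^{1/19}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:laplace} and \ref{thm:landau} for $\gamma=1$]
The quantitative isoperimetric inequality of Fusco, Maggi and Pratelli \cite{FMP} states that there is a $c_0>0$, depending only on $d$, such that
$$
\Per(E)\geq\Per(E^*)\bigl(1+c_0\,\alpha(E)^2\bigr)
$$
for all measurable $E\subset\R^d$ with $0<|E|<\infty$. Let $\epsilon=|E\triangle\Omega|/|\Omega|$. If $\epsilon\leq1/2$, then $\Per(E^*)\geq(1-\epsilon)\Per(\Omega^*)$ and $|\alpha(E)-\alpha(\Omega)|\leq C\epsilon$. Since $\alpha\leq2$, it follows that
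\begin{equation}\label{eq:iso}
\Per(E)\geq\Per(\Omega^*)\Bigl(1+c_0\,\alpha(\Omega)^2-C\,\frac{|E\triangle\Omega|}{|\Omega|}\Bigr).
\end{equation}
For $\epsilon>1/2$ this is trivially true if $C$ is large.

Put $R=|\Omega|^{1/d}$. We may assume that $R$ is large and $B$ is small, since otherwise the claim follows from $\cD\geq0$. We may also assume that $\cD\leq(1+4c_0)\sigma\Per(\Omega^*)$, so that $\cD\leq CR^{d-1}$.

Let $\ell=R^{11/12}$, and let $f=\varphi_r*\1_\Omega$ be as in Remark \ref{rem:per}(c). By \eqref{eq:moll},
$$
\int_0^1|\{f>s\}\triangle\Omega|\,ds=\|f-\1_\Omega\|_1\leq C\ell\cD\leq CR^{-1/12}|\Omega|\,.
$$
The coarea formula and \eqref{eq:iso} now give
$$
P_\ell(\Omega)\geq\int_0^1\Per(\{f>s\})\,ds\geq\Per(\Omega^*)\bigl(1+c_0\,\alpha(\Omega)^2-CR^{-1/12}\bigr)\,.
$$
We insert this into Theorem \ref{thm:general} and use $\ell^{-1/11}=R^{-1/12}$.
\end{proof}

\section{Higher Riesz means and shape optimization}\label{sec:higher}

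Let $\cD_\gamma(\Lambda):=|\Omega|G_\gamma^B(\Lambda)-\Tr(H_\Omega-\Lambda)_-^\gamma$. For $\gamma>1$ we have the Aizenman--Lieb formula
\begin{equation}\label{eq:al}
\cD_\gamma(\Lambda)=\gamma(\gamma-1)\int_0^\Lambda(\Lambda-\lambda)^{\gamma-2}\,\cD_1(\lambda)\,d\lambda\,.
\end{equation}
The lower bounds on $\cD_1(\lambda)$ from Section \ref{sec:proof} hold for all $\lambda>0$, and they are linear combinations of positive powers of $\lambda$. The integral in \eqref{eq:al} sends $\Lsc{1,d-1}\lambda^{(d+1)/2}$ to $\Lsc{\gamma,d-1}\Lambda^{\gamma+(d-1)/2}$. It sends any other positive power $\lambda^p$ to a constant multiple of $\Lambda^{p+\gamma-1}$. This proves Theorems \ref{thm:laplace}, \ref{thm:landau} and \ref{thm:general} for $\gamma>1$.

\begin{proof}[Proof of Corollary \ref{cor:shape}]
For part (a) we combine Theorem \ref{thm:laplace} with \eqref{eq:weyl} for the ball, where the relative error is $O(\Lambda^{-1/22})$. This gives
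$$
\Tr(-\Delta_\Omega-\Lambda)_-^\gamma-\Tr(-\Delta_{\Omega^*}-\Lambda)_-^\gamma\leq\Lambda^{\gamma+\frac{d-1}2}\bigl(C\Lambda^{-\frac1{24}}-c\,\alpha(\Omega)^2\bigr)\,,
$$
which implies both assertions.

For part (b) we use $\sum_{j\leq k}\lambda_j\geq k\Lambda_k-\Tr(-\Delta_\Omega-\Lambda_k)_-$ and apply Theorem \ref{thm:laplace} with $\gamma=1$. It remains to note that $\Lsc{1,d}|\Omega|\Lambda_k^{1+d/2}=\frac2{d+2}k\Lambda_k$ and that $\sqrt{\Lambda_k}|\Omega|^{1/d}$ is a constant multiple of $k^{1/d}$.
\end{proof}

\begin{remark}
The constant $\frac14\Lsc{\gamma,1}$ in Theorem \ref{thm:landau} is optimal for each fixed $B>0$. Indeed, let $\Omega$ be a disk and use real eigenfunctions of $-\Delta_\Omega$ as trial functions for $H_\Omega$. This gives
$$
\Tr(H_\Omega-\Lambda)_-\geq\Tr(-\Delta_\Omega-\Lambda)_--O(\Lambda)\,,
$$
while $G_1^B(\Lambda)=G_1^0(\Lambda)+O(\Lambda)$. By \eqref{eq:weyl} and \eqref{eq:al}, the disk saturates the bound to second order as $\Lambda\to\infty$.
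\end{remark}

\end{document}
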